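# Continuity of the Order–Disorder Transition in a Two-Layer Quantum Antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $T=0$ order–disorder transition of the two-layer Heisenberg antiferromagnet is continuous. The sublattice magnetization depends continuously on the coupling ratio and vanishes at the critical point, and the ground-state energy is continuously differentiable. The finite-size order parameters used in Monte Carlo work converge to the spontaneous magnetization. More generally, on any periodic bipartite lattice, all ergodic ground states have staggered moments of equal length, and the energy has no kink as a function of the positive couplings. The proof imitates a weak frustrating interaction by dilute defects in imaginary time that respect the Lee–Yang theorem.

---

The theory of quantum critical antiferromagnets [1] presupposes that Néel order can disappear continuously when a coupling is varied at zero temperature. The two-layer Heisenberg model is the standard microscopic example. Its transition has been located to high precision, but the evidence that it is continuous comes from series and finite lattices, which cannot exclude a small jump. In this Letter we prove that there is no jump, either in the order parameter or in the slope of the energy.

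With the in-plane exchange as the unit of energy, the hamiltonian is

$$
H=\sum_{a=1,2}\sum_{\langle i,j\rangle}\vec S_{a,i}\cdot\vec S_{a,j}+J\sum_i \vec S_{1,i}\cdot\vec S_{2,i},\tag{1}
$$

with spin $\frac12$ on two periodic $L\times L$ planes, $L$ even. Hida's series gave the critical ratio $J_c=2.56$ [2]. Sandvik and Scalapino obtained $J_c=2.51\pm0.02$ from quantum Monte Carlo and found scaling consistent with the 3D Heisenberg class [3]. Larger simulations give $2.5220(1)$ [4]. For large spin, a mean-field theory predicted a first-order transition [5], although series expansions showed no sign of one [6].

Rigorous results concern the two ends of the phase diagram. Chadha *et al.* proved that the ground state of a single plane has Néel long-range order as $L\to\infty$ [7]. Grover proved that for $J\ge10$ the model (1) has a gap independent of $L$, for large $L$ [8]. Continuity of the transition is known for a solvable bilayer with long-range exchange [9], and for classical and quantum Ising models through random-current representations [10]. We know of no earlier proof for a short-range Heisenberg antiferromagnet.

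Most of our argument applies to any connected bipartite graph, with sublattice signs $\varepsilon_x=\pm1$ and a coupling $J_{xy}>0$ on each bond. We assume that $\mathbb Z^d$ acts freely, preserves signs and couplings, and has finitely many orbits of sites and bonds. Put $\vec\sigma_x=\varepsilon_x\vec S_x$, and let $\sigma_x$ be its $z$ component. On a torus with $N$ sites define

$$
T_{xy}=\tfrac12+2\,\vec\sigma_x\cdot\vec\sigma_y,\qquad K=\sum_{\rm bonds}J_{xy}T_{xy},\qquad O=\sum_x\sigma_x .
$$

Thus $K={\rm const}-2H$. The spontaneous staggered magnetization is

$$
m=f_0'(0^+),\qquad f_0(h)=\lim_{N\to\infty}N^{-1}\lambda_{\max}(K+hO).
$$

By a *ground state* of the infinite system we mean an invariant state of minimal energy density, and by a *phase* an ergodic ground state. Let $\vec M(\omega)$ be the mean of $\vec\sigma_x$ per site in the state $\omega$. Let $X_R$ be the squared length of the average of $\vec\sigma_x$ over a cube of $R^d$ cells. We use the following standard facts [11]:

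- Every ground state is a mixture of phases.
- In a phase, $\omega(X_R)\to|\vec M(\omega)|^2$ as $R\to\infty$.
- The maximum of $M^z$ over ground states equals $m$ and is attained by a phase. By rotation symmetry, $|\vec M(\omega)|\le m$.

**Theorem 1.** *Every phase has $|\vec M(\omega)|=m$. Hence $\omega(X_R)\to m^2$ in every ground state.*

**Theorem 2.** *The ground-state energy density is a continuously differentiable function of the positive periodic couplings.*

For the bilayer, the order parameters of Ref. [3] are

$$
m_1(L,J)^2=3\Big\langle\Big(\frac1{L^2}\sum_i\sigma_{1,i}\Big)^2\Big\rangle,\qquad
m_2(L,J)^2=3\Big\langle\Big(\frac{O}{2L^2}\Big)^2\Big\rangle ,
$$

evaluated in the finite-size ground state, which is a unique singlet [12].

**Theorem 3.** *For the model (1), $m(J)$ is continuous on $[0,\infty)$. As $L\to\infty$, $m_1(L,J)\to m(J)$ locally uniformly for $J\ge0$, and $m_2(L,J)\to m(J)$ locally uniformly for $J>0$. The critical ratio $J_c=\min\{J:m(J)=0\}$ lies in $(0,10]$, and*

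$$
\lim_{J\to J_c}m(J)=m(J_c)=0 .
$$

Only the statement $0<J_c\le10$ uses Refs. [7,8]. Theorem 3 also turns the Koma–Tasaki inequality $m\ge\limsup_L m_2$ [13] into an equality, both for the bilayer and for the square lattice.

The idea is as follows. Suppose some phase had a moment shorter than $m$. A weak frustrating term $-X_R$ would select that phase, while a weak staggered field would select the phase with moment $m$. Their competition would produce a singularity at nonzero field. The Lee–Yang theorem forbids such singularities, but it does not cover frustrating terms. We therefore imitate $-X_R$ by defects to which it does apply.

We first fix a basis. Rotate the spins with $\varepsilon_x=-1$ by $\pi$ about the $y$ axis, and label states by $\alpha_x=2\sigma_x=\pm1$. The matrix elements of $T_{xy}$ are then

$$
\delta_{\alpha_x\alpha_y'}\delta_{\alpha_y\alpha_x'}\quad(\varepsilon_x=\varepsilon_y),\qquad
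\delta_{\alpha_x\alpha_y}\delta_{\alpha_x'\alpha_y'}\quad(\varepsilon_x\ne\varepsilon_y).\tag{2}
$$

On a bond, $T_{xy}$ is twice a projector. For any three distinct sites, the identity $\{\vec S_x\cdot\vec S_y,\vec S_y\cdot\vec S_z\}=\frac12\vec S_x\cdot\vec S_z$ gives

$$
\{T_{xy},T_{yz}\}=T_{xy}+T_{yz}+T_{xz}-1.\tag{3}
$$

A matrix $U$ is called *Lee–Yang* (LY) if its generating polynomial

$$
\sum_{\alpha,\alpha'}U_{\alpha\alpha'}\prod_{x:\,\alpha_x=-1}u_x\prod_{x:\,\alpha'_x=-1}v_x
$$

has no zero with all $|u_x|,|v_x|<1$. Tensor products, nonzero matrix products and nonzero limits of LY matrices are LY. The matrix $e^{t(K+hO)}$ is LY for $t\ge0$, nonnegative couplings and ${\rm Re}\,h\ge0$ [14].

Our partition functions are $Z=\langle\mathbf 1|U|\mathbf 1\rangle$. Here $\mathbf 1$ is the vector with all entries equal to one, and $U$ is a time-ordered product over $[0,\beta]$. Suppose $U$ depends analytically on a parameter and is LY throughout a domain. Then $\langle\mathbf 1|e^{\epsilon O}Ue^{\epsilon O}|\mathbf 1\rangle\ne0$ for $\epsilon>0$, because it is proportional to an interior value of the polynomial. By Hurwitz's theorem, $Z$ has no zero in that domain unless it vanishes identically.

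We need three lemmas. The first concerns a three-spin gate. Its polynomial is Grace-like in Ruelle's sense [15], and the signature test in the proof is the usual one for stable quadratic forms [16].

**Lemma 1.** *For distinct sites $x,y,z$ and $0<a,b\le1$, the following matrix is LY:*

$$
D=1+aT_{xy}+bT_{yz}+\tfrac14ab\,T_{xz}.\tag{4}
$$

*Proof.* Write $c=ab/4$. Set $(p_i,q_i)=(u_i,-1/v_i)$ if $\varepsilon_i=1$, and $(p_i,q_i)=(v_i,-1/u_i)$ otherwise. By (2), the generating polynomial is $Q/(q_xq_yq_z)$, where

$$
Q=\sum_\pi c_\pi\prod_i\,(q_{\pi(i)}-p_i).
$$

The coefficient $c_\pi$ equals $1,a,b,c$ for $\pi={\rm id},(xy),(yz),(xz)$, respectively.

Suppose there is a zero with $|p_i|<1<|q_i|$. The generating polynomial has nonzero constant term, and $Q$ is not divisible by any $p_i-p_j$ or $q_i-q_j$, since $Q>0$ at $p=0$, $q=1$. Moving along the zero set, we may therefore take the six points finite and distinct. About a generic center near $0$, the largest open disc free of the $q_i$ contains all the $p_i$ and has exactly one $q_i$, say $q_z$, on its boundary.

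Möbius maps preserve the zeros of $Q$. Choose one that sends $q_z$ to infinity and this disc to the lower half-plane, and put $r_i=-p_i$. The coefficient of $q_z$ in $Q$ is

$$
\begin{aligned}
F={}&(q_x+r_x)(q_y+r_y)+a(q_y+r_x)(q_x+r_y)\\
&+b(q_x+r_x)(q_y+r_z)+c(q_y+r_y)(q_x+r_z).
\end{aligned}
$$

It must vanish at a point $\xi+i\xi'$ with all components of $\xi'$ positive. Then $F(\xi)=F(\xi')>0$, and $\xi,\xi'$ are orthogonal with respect to $F$. So the form $F$ has two positive eigenvalues.

On the other hand, $F$ is invariant under $(q,r)\to(q+t,r-t)$, so we may set $r_z=0$ in counting them. The remaining $4\times4$ Hessian has zero diagonal and positive off-diagonal entries. Its $3\times3$ principal submatrices thus have signature $(+,-,-)$. The products of its complementary entries are

$$
P_1=(1+a)(1+a+b+c),\qquad P_2=(1+b)(1+c),\qquad P_3=a^2,
$$

and its determinant is

$$
(P_1-P_2-P_3)^2-4P_2P_3=a^2b^2+b^2c^2+c^2a^2-2abc(2+a+b+c).
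$$

For $c=ab/4$ this equals $a^2b^2[(a^2+b^2)/16-(a+b+c)/2]<0$. By interlacing there is only one positive eigenvalue, a contradiction. The determinant is symmetric in $a,b,c$, so the cases of $q_x$ and $q_y$ are the same. ∎

By (3), the exponential of $aT_{xy}+bT_{yz}$ contains $T_{xz}$ with coefficient $ab/2$ at second order. The gate (4) has only half as much, and this deficit will act as a frustrating coupling.

The second lemma is a variational bound. A similar inequality is known for time-periodic parabolic equations [17].

**Lemma 2.** *If $U_1,\dots,U_n$ are symmetric, positive definite and entrywise nonnegative, then*

$$
\ln\langle\mathbf 1|U_n\cdots U_1|\mathbf 1\rangle\ge\lambda_{\max}\Big(\sum_k\ln U_k\Big).
$$

*Proof.* Let $\psi_0=\mathbf 1$ and $\psi_k=U_k\psi_{k-1}$, and let $\Lambda_k$ be diagonal with entries $\psi_k(\alpha)/\psi_{k-1}(\alpha)$. The nonnegative matrix $\Lambda_k^{-1}U_k$ fixes the positive vector $\psi_{k-1}$, so its spectral radius is one. Hence $U_k\le\Lambda_k$ as operators, and $\ln U_k\le\ln\Lambda_k$ by operator monotonicity. The sum of the $\ln\Lambda_k$ is diagonal with entries $\ln\psi_n(\alpha)\le\ln\langle\mathbf 1|\psi_n\rangle$. ∎

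In particular, $(\beta N)^{-1}\ln\langle\mathbf 1|e^{\beta(K+hO)}|\mathbf 1\rangle\to f_0(h)$ as $\beta,N\to\infty$, the upper bound being trivial.

Write $\langle A\rangle$ for $Z$ with $A$ inserted at a given time, divided by $Z$. The third lemma uses the loop representation [18].

**Lemma 3.** *Suppose $U$ is built from the $T_{xy}$ with nonnegative coefficients and from nonnegative staggered fields. Then inserting any $k$ factors $T_{xy}$, at any times, multiplies $Z$ by a number in $[0,4^k]$.*

*Proof.* Expand $U$ in the $T_{xy}$. By (2), each term is a collection of loops and open strands, each carrying a constant $\alpha$. Each has weight $2\cosh\phi$, where $\phi\ge0$ is half the field integrated along it. Cutting a loop leaves the weight unchanged, and cutting an open strand multiplies it by a number in $[1,2]$. The configurations with and without one extra $T_{xy}$ become identical after two cuts. Their weights therefore differ by a factor of at most $4$. ∎

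We can now define the defects. Take a bond $xy$, a third site $z$ and a small $\tau>0$. A *defect at time $t$* switches off the bond $xy$ during a window of length $\ell=\tau/J_{xy}$ centered at $t$. It also inserts the gate (4) at time $t$, with

$$
1+aT_{xy}=e^{\tau T_{xy}},\qquad b=\tau^{3/2}.
$$

Thus $a=\tau+O(\tau^2)$. Abbreviate $T,T',T''=T_{xy},T_{yz},T_{xz}$. Expanding the logarithm about $e^{\tau T}$ gives

$$
\ln D-\tau T=V+O(b\tau^2+b^2)=V+O(\tau^3),\tag{5}
$$

where, by (3),

$$
V=b\Big(T'-\frac\tau2\{T,T'\}+\frac\tau4T''\Big)
=b\Big[\Big(1-\frac\tau2\Big)T'-\frac\tau2T-\frac\tau4T''+\frac\tau2\Big].\tag{6}
$$

The same operator $V$ governs the effect of a defect on $Z$. Consider a system that may already contain other defects, and whose couplings and fields differ from those of $K$ by $O(\delta)$, the fields being nonnegative. Call a new defect *isolated* if its window lies in $[0,\beta]$ and meets no window of a defect involving a site within distance one of $x$, $y$ or $z$. We claim that an isolated defect changes $Z$ to $Z'$ with

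$$
Z'/Z=1+\langle V\rangle+O(\tau^3)+O(\delta).\tag{7}
$$

Here and in (5), the constant in $O(\tau^3)$ depends only on the graph and its couplings.

To prove (7), first remove the $O(\delta)$ perturbations near $x,y,z$ during the window. By Lemma 3 this costs $O(\delta)$. Let $B$ be the sum of the terms of $K$, other than $J_{xy}T$, that touch $x$, $y$ or $z$. Let $Z_0$ be the partition function with both $J_{xy}T$ and $B$ switched off in the window. Write $[A]_0$ for the normalized insertion of $A$ into $Z_0$ at time $t$.

Expand in the switched-off bonds. By Lemma 3, the terms with $k$ of them total at most $(C\tau)^k/k!$. In $Z_0$ the spins $x,y,z$ are idle during the window, so $T,T',T''$ can be moved freely in time as long as they do not pass a factor $B$. Moving a factor $B$ to time $t$ changes an insertion by $O(\tau)$. Indeed, its time derivative inserts the commutator of $B$ with boundedly many bonds, to which Lemma 3 applies. With $\mathcal B$ the sum of the terms of first and second order in $B$ alone, we obtain

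$$
\begin{aligned}
Z/Z_0&=\big[e^{\tau T}+\tfrac12\tau\ell\{T,B\}\big]_0+\mathcal B+O(\tau^3),\\
Z'/Z_0&=Z/Z_0+b\big[T'+\tfrac14\tau T''+\tfrac12\ell\{T',B\}\big]_0+O(\tau^3),\\
\langle T'\rangle Z/Z_0&=\big[T'+\tfrac12\tau\{T,T'\}+\tfrac12\ell\{T',B\}\big]_0+O(\tau^2).
\end{aligned}
$$

In the second line we used that $B$ falls before or after $T$ with equal weight, whether $T$ is spread over the window or placed at its center. Subtract $b$ times the third line from the second. Since $Z/Z_0=1+O(\tau)$, and $[A]_0=\langle A\rangle+O(\tau)$ for $A=T''$ and $A=\{T,T'\}$, this gives (7).

Next we combine defects so as to produce $-X_R$. Let $\bar X_R$ be the average of $X_R$ over translations. For every $R$ and every $\kappa>0$ there are finitely many defect types $j$, rates $\rho_j\ge0$, and a periodic operator $W={\rm const}+\sum_{\rm bonds}w_{xy}T_{xy}$ with real $w_{xy}$, such that

$$
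W+\sum_j\rho_j\sum_{\rm translates}V_j=-N\bar X_R,\qquad\sum_j\rho_j\tau_j^3\le\kappa.\tag{8}
$$

To see this, note that the periodic interactions having such a representation for every $\kappa$ form a convex cone. It contains the constants and $\pm T_{xy}$ for every bond. If $x$ and $z$ are at distance $n\ge2$, choose a neighbor $y$ of $x$ at distance $n-1$ from $z$. Equation (6) then reads

$$
-T_{xz}=\frac4{b\tau}V-\Big(\frac4\tau-2\Big)T_{yz}+2T_{xy}-2 .
$$

The first term contributes $4\tau^{1/2}$ to the sum $\sum_j\rho_j\tau_j^3$. Choose $\tau$ small, and then represent the multiple of $-T_{yz}$ to any desired accuracy by induction on $n$. Thus every $-T_{xz}$ lies in the cone. So does $-X_R$, since $X_R$ is a constant plus a positive combination of the $T_{xz}$.

*Proof of Theorem 1.* Fix $R$, $\kappa$ and the data in (8). Evolve with $K+\delta W+hO$, taking $\delta>0$ so small that all couplings stay positive. Add each translate of each defect type at the times of an independent Poisson process of rate $\delta\rho_j$. A bond is off on the union of its windows. Define the quenched average

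$$
f(\delta,h)=(\beta N)^{-1}\,\mathbb E\ln Z .
$$

We do not display errors that vanish as $\beta,N\to\infty$ with everything else fixed.

By Lemma 1, every realization of $Z$ is nonzero for ${\rm Re}\,h>0$. It is also even in $h$ and of exponential type, so $Z(h)=Z(0)\prod_k(1+h^2/\theta_k^2)$ with real $\theta_k$. Now $|h^2+\theta^2|\ge(|h|^2+\theta^2)\cos\arg h$, and $0\le\partial_hf\le\frac12$ for real $h\ge0$. Therefore

$$
P(s)=\frac{f(\delta,s\delta)-f_0(0)}{\delta}
$$

is analytic for ${\rm Re}\,s>0$, with

$$
|P'(s)|\le\frac1{2\cos\arg s}.\tag{9}
$$

For a lower bound on $P$, apply Lemma 2 to each realization. As trial state use the restriction of any ground state $\omega$ to the finite box. Overlapping or truncated windows only help, because $T_{xy}\ge0$ on bonds. Averaging and using (5) and (8), we get for $0\le s\le2$

$$
P(s)\ge sM^z(\omega)-\omega(X_R)-C\kappa-O(\delta).\tag{10}
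$$

Here $C$ depends only on the graph and its couplings.

For an upper bound, differentiate in $\delta$. The derivative of a Poisson average with respect to its rate is the integrated mean effect of adding one point [19], here $\ln(Z'/Z)\le Z'/Z-1$. The added defect is isolated with probability $1-O(\delta)$, and otherwise its effect is bounded by Lemma 3. The probability that a given bond is off at a given time is also $O(\delta)$. So (7) and (8) give

$$
\frac{d}{d\delta}f(\delta,s\delta)\le s\mu-\overline{\langle\bar X_R\rangle}+C\kappa+O(\delta),
\qquad \mu=\partial_hf(\delta,s\delta),\tag{11}
$$

where the long bar averages over time and defects.

Two estimates control the right side. First, by (2), $X_R$ is the square of the block average of $\sigma_x$ plus an entrywise nonnegative matrix. Diagonal insertions are averages in a probability measure. Jensen's inequality therefore gives $\overline{\langle\bar X_R\rangle}\ge\mu^2$.

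Second, Lemma 3 gives $|f(\delta,h)-f_0(h)|=O(\delta)$ for $h\ge0$. Since $f$ is convex in $h$, for any fixed $h_0>0$

$$
\mu\le\frac{f_0(h_0)-f_0(0)+O(\delta)}{h_0-s\delta}.
$$

Thus $\mu\le m+o(1)$ as $\delta\to0$. For $s\ge1$, the function $s\mu-\mu^2$ is increasing on $[0,\frac12]$. Integrating (11) now yields

$$
P(s)\le sm-m^2+C\kappa+o(1),\qquad 1\le s\le2.\tag{12}
$$

Take a sequence with $R\to\infty$ and $\kappa\to0$. At each step choose $\delta$ small enough, and then $\beta$ and $N$ large enough, that all errors tend to zero. Use (10) with a phase having $M^z=m$. Together with (12), it shows that $P(s)\to sm-m^2$ on $[1,2]$. By (9) and Vitali's theorem, the convergence extends to all ${\rm Re}\,s>0$. Since $|P'|\le\frac12$ on the positive real axis, also $P(0)\to-m^2$.

Finally, (10) at $s=0$ gives $-m^2\ge-|\vec M(\omega)|^2$ for an arbitrary phase $\omega$. Hence $|\vec M(\omega)|=m$. The statement for general ground states follows by ergodic decomposition. ∎

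*Proof of Theorem 2.* The energy density is concave in the couplings, so it suffices to show that each partial derivative exists. Fix a bond $xy$, and let $t_-\le t_+$ be the extreme values of $\omega(T_{xy})$ over ground states. Up to normalization these are the two one-sided derivatives. Both are attained by phases. By Theorem 1 and a rotation, we may take $M^z=m$ in both.

Choose a unit cell of $n_0$ sites containing $x$ and $y$, and let $O_c$ be the sum of its $\sigma$'s. For small $a_0,\theta>0$ and complex $|\zeta|\le1$, define

$$
G=e^{\gamma O_c}(1+aT_{xy})e^{\gamma O_c},\qquad a=a_0(1+\theta\zeta)^2,\qquad\gamma=3\theta\sqrt{a_0}.
$$

This gate is LY. Indeed, the polynomial of $1+aT_{xy}$ is that of the identity multiplied by $1+ar$, where

$$
r=\frac{(1+u_xu_y)(1+v_xv_y)}{(1+u_xv_x)(1+u_yv_y)} .
$$

Since $1+aT_{xy}$ is LY for every real $a>0$, the function $r$ omits $(-\infty,0]$ on the unit polydisc. So $\sqrt r$ has positive real part, and it equals $1$ at the origin. The field factors in $G$ shrink all variables by $e^{-\gamma}$. The Schwarz lemma then gives $|\sqrt r-1|\le e^{-\gamma}|\sqrt r+1|$, whence

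$$
4\,{\rm Re}\sqrt r\ge(1-e^{-2\gamma})|r|.
$$

At a zero, $\sqrt r=\pm i/\sqrt a$, which would force $4|{\rm Im}\sqrt a|\ge1-e^{-2\gamma}$. For small $\gamma$ this contradicts $|{\rm Im}\sqrt a|\le\gamma/3$.

Set $h=0$, insert each translate of $G$ at Poisson rate $\delta$, and lower the coupling of the translates of $xy$ by $\delta a_0$. Let $\Phi(\zeta)$ be $\mathbb E\ln Z$ per cell and per unit time. It is analytic for $|\zeta|<1$. For real $\zeta$ and $\delta\to0$,

$$
\frac{\Phi(\zeta)-n_0f_0(0)}{\delta}=2\gamma n_0m+\max_\pm\,(a-a_0)t_\pm+O(\gamma^2+\gamma a_0+a_0^2)+o(1).\tag{13}
$$

The lower bound in (13) is Lemma 2, applied to the three factors of $G$ with the two phases just chosen. For the upper bound, differentiate in $\delta$ as before and use

$$
\ln\langle G\rangle\le2\gamma\langle O_c\rangle+a\langle T_{xy}\rangle+O(\gamma^2+\gamma a_0).
$$

Convexity in $h$ bounds the average of $\langle O_c\rangle$ by $n_0m+o(1)$. Also, $Z$ is a power series in $J_{xy}$ with nonnegative coefficients, so $\ln Z$ is convex in $\ln J_{xy}$. The same comparison with the defect-free system therefore places the average of $\langle T_{xy}\rangle$ within $o(1)$ of $[t_-,t_+]$. This proves (13).

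After the infinite-volume limit, let $\delta$, $a_0$ and $\theta$ tend to zero in that order. By (13), along a diagonal sequence,

$$
\frac{\Phi(\zeta)-\Phi(0)}{2\delta\theta a_0}\longrightarrow\max(\zeta t_-,\zeta t_+),\qquad-1\le\zeta\le1 .
$$

Since $Z$ has nonnegative coefficients in $a$, we have ${\rm Re}\,\Phi(\zeta)\le\Phi(1)$ throughout the disc. By the Borel–Carathéodory inequality, the functions on the left are locally uniformly bounded. Their limit is thus analytic at $\zeta=0$, which forces $t_-=t_+$. ∎

We now return to the two-layer model. Its reflection positivity converts the absence of phase coexistence into continuity, much as in the Ising case [10].

*Proof of Theorem 3.* Let

$$
g_\pm(k)=\frac1{2L^2}\Big\langle\Big|\sum_ie^{{\rm i}k\cdot i}(\sigma_{1,i}\pm\sigma_{2,i})\Big|^2\Big\rangle,\qquad E_k=2-\cos k_1-\cos k_2 .
$$

The bilayer is an $L\times L\times2$ torus with coupling $J/2$ in the third direction. Gaussian domination bounds the corresponding susceptibilities by $C/E_k$ and $C/(E_k+J)$, and the double commutators are at most $C(1+J)$. This gives the ground-state infrared bounds [20]

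$$
g_+(k)\le C\sqrt{\frac{1+J}{E_k}},\qquad g_-(k)\le C\sqrt{\frac{1+J}{E_k+J}},\tag{14}
$$

with $C$ independent of $L$ and $J$.

Let $X_R^{(n)}$ be the squared average of $\vec\sigma$ over an $R\times R$ block in $n=1$ or $2$ planes, with $R$ even. In its Fourier sum, the $k=0$ term is $m_n^2$ and all terms are nonnegative. Apply (14) directly for $0<|k|\le1/R$, and together with Parseval's identity for $|k|>1/R$. The result is

$$
0\le\langle X_R^{(n)}\rangle-m_n(L,J)^2\le\frac{C\sqrt{1+J}}R .\tag{15}
$$

For $J>0$ we also have $m_1^2-m_2^2=3g_-(0)/2L^2\to0$, locally uniformly in $J$.

Take any sequences $L_k\to\infty$ and $J_k\to J$. Along a subsequence, the finite-size ground states converge to a ground state $\omega$ at coupling $J$. If $J>0$, Theorem 1 gives $\omega(X_R^{(2)})\to m(J)^2$. By (15), both $m_2(L_k,J_k)$ and $m_1(L_k,J_k)$ then tend to $m(J)$. If $J=0$, apply Theorem 1 to a single plane and use (15) with $n=1$. Since the sequences were arbitrary, the convergence is locally uniform and the limit $m(J)$ is continuous.

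Reference [7] gives $m(0)>0$. For $J\ge10$, the gap $\Delta$ of Ref. [8] gives $\Delta\langle O^2\rangle\le\frac12\langle[O,[H,O]]\rangle=O(L^2)$, so $m(J)=0$. The zero set of $m$ is closed, and hence has a least element $J_c\in(0,10]$. ∎

At $J_c$, Eq. (15) shows that every infinite-volume limit of the ground states obeys $\omega(X_R^{(n)})\le C/R$. If the critical correlations decay as $r^{-(1+\eta)}$, the form used in Ref. [3], then necessarily $\eta\ge0$.

The results extend to any spin $S$. Replace each spin by $2S$ spins $\frac12$, and each bond by all $(2S)^2$ bonds between the copies. By the Perron–Frobenius theorem, a top eigenvector of $K+hO$ can be chosen symmetric in the copies at each site. So $f_0$ is unchanged apart from normalization, and every phase of the spin-$S$ model is a phase of the new one. Theorems 1 and 2 follow. Since (14) holds with an $S$-dependent constant, the continuity and convergence statements of Theorem 3 follow as well. This rules out the first-order transition predicted at large $S$ in Ref. [5].

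In conclusion, the sublattice magnetization of the two-layer antiferromagnet goes to zero continuously at the order–disorder transition, and the ground-state energy has no kink there. The structure-factor extrapolation used in simulations converges to the true order parameter at every coupling. We have not improved the numerical value of $J_c$, determined the critical exponents, or excluded a reappearance of order above $J_c$. Any such further transition would also be continuous.

---

[1] S. Chakravarty, B. I. Halperin, and D. R. Nelson, Phys. Rev. B **39**, 2344 (1989).

[2] K. Hida, J. Phys. Soc. Jpn. **61**, 1013 (1992).

[3] A. W. Sandvik and D. J. Scalapino, Phys. Rev. Lett. **72**, 2777 (1994); cond-mat/9401047.

[4] L. Wang, K. S. D. Beach, and A. W. Sandvik, Phys. Rev. B **73**, 014431 (2006).

[5] K.-K. Ng, F. C. Zhang, and M. Ma, Phys. Rev. B **53**, 12196 (1996).

[6] M. P. Gelfand, Zheng Weihong, C. J. Hamer, and J. Oitmaa, cond-mat/9705201.

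[7] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer, and E. Khalaf, arXiv:2611.03241, Eq. (26). Their computer-assisted bound is $m_1^2/3\ge7.63\times10^{-4}$ for a single plane as $L\to\infty$.

[8] T. Grover, arXiv:2611.07400, section "Application to the Heisenberg bilayer."

[9] C. Gros, W. Wenzel, and J. Richter, cond-mat/9510151.

[10] M. Aizenman, H. Duminil-Copin, and V. Sidoravicius, Commun. Math. Phys. **334**, 719 (2015); J. E. Björnberg, Commun. Math. Phys. **337**, 879 (2015); A. Raoufi, Ann. Probab. **48**, 760 (2020).

[11] O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics* (Springer), Secs. 4.3 and 6.2.

[12] E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).

[13] T. Koma and H. Tasaki, Commun. Math. Phys. **158**, 191 (1993); H. Tasaki, arXiv:1807.05847.

[14] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971). For the tensor formulation see S. Bravyi, D. Gosset, Y. Liu, and B. Wong, arXiv:2607.14401.

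[15] D. Ruelle, math-ph/0009030. For Lee–Yang theorems beyond ferromagnetic pair couplings in Ising systems, see D. Ruelle, arXiv:0811.1327, and J. L. Lebowitz, D. Ruelle, and E. R. Speer, arXiv:1204.0558.

[16] Y.-B. Choe, J. G. Oxley, A. D. Sokal, and D. G. Wagner, Adv. Appl. Math. **32**, 88 (2004).

[17] V. Hutson, W. Shen, and G. T. Vickers, Proc. Amer. Math. Soc. **129**, 1669 (2001).

[18] B. Tóth, Lett. Math. Phys. **28**, 75 (1993); M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994).

[19] G. Last and M. Penrose, *Lectures on the Poisson Process* (Cambridge, 2017), Chap. 19.

[20] F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb, and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).
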